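\documentclass{llncs}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{algorithmic}
\usepackage[boxed]{algorithm}

\begin{document}
\pagestyle{plain}

\title{The Cell-Probe Complexity of\\ Meldable Priority Queues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Priority queues are known to be no harder than sorting, and they can be
made meldable at an additive cost of $O(\alpha(N))$ per operation, where
$\alpha$ is the inverse Ackermann function. We show that this cost
cannot in general be avoided. We study sequences of $N$ operations on
$O(\log N)$-bit items, with memory cells of $w$ bits, and obtain tight
amortized bounds for three problems:
\begin{enumerate}
\setlength{\itemsep}{0pt}
\item
Meldable priority queues have cell-probe complexity
$\Theta(1+\alpha(N)\log N/w)$.
\item
On a word RAM with $w=\Theta(\log N)$, meldable priority queues with keys
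at most $\log N$ have complexity $\Theta(\alpha(N))$, although constant
time suffices without melds.
\item
Union-find has cell-probe complexity $\Theta(1+\alpha(N)\log N/w)$ when
all the finds are announced in advance.
\end{enumerate}
The lower bounds hold for Las Vegas data structures, and they use neither
decrease-key nor the deletion of a specified item.
\end{abstract}

\section{Introduction}
Many algorithms maintain a partition of their input into groups, merge
the groups over time, and repeatedly take the cheapest remaining element
of a group. For example, algorithms for minimum arborescences contract
cycles and then ask for the lightest edge entering the contracted vertex
(e.g., see~\cite{ggst,mttz}). The data structure behind such algorithms is
the meldable priority queue. In the comparison model, melding adds nothing
to the asymptotic cost of a priority queue~\cite{ft}. With integer keys,
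however, priority queues can be much faster, and so one has to ask again
whether melding is free.

\subsection{Meldable Priority Queues}
Let $N$ be a known bound on the number of operations, and write
$[N]=\{1,\ldots,N\}$. An \emph{item} consists of a \emph{key} in $[N]$ and
a unique \emph{name} in $[N]$. A \emph{meldable priority queue} maintains
disjoint sets of items, called \emph{heaps}, under three operations:
\begin{itemize}
\setlength{\itemsep}{0pt}
\item
\texttt{make}$(x)$ creates a heap containing the single item $x$.
\item
\texttt{meld}$(H,H')$ replaces the heaps $H$ and $H'$ by their union.
\item
\texttt{extractMin}$(H)$ removes and returns an item of $H$ of minimum key.
\end{itemize}
An insertion is a \texttt{make} followed by a \texttt{meld}. The caller
refers to each heap by a one-word \emph{handle}. The data structure
chooses this handle, and may change it in any operation on that heap.
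Note that the data structure is never asked which heap contains a given
item.

We use the following form of Ackermann's function, where $f^{(t)}$ is the
$t$-fold iterate of $f$:
\[
A_0(x)=x+1,\qquad A_{i+1}(x)=A_i^{(x+1)}(x),\qquad
\alpha(N)=\min\{i\colon A_i(1)\ge N\}.
\]
All logarithms are to base $2$.

\subsection{Cell-Probe Algorithms}
In the \emph{cell-probe model}~\cite{yao81}, memory consists of $w$-bit
cells with $w$-bit addresses. We assume $w\ge 2\lceil\log N\rceil$, so
that an item fits in a cell. A \emph{probe} reads a cell and may overwrite
it. An operation may do any amount of private computation, but its private
memory is erased when it returns. Its cost is one plus the number of its
probes.

Lower bounds in this model apply to a word RAM with any instruction set.
Ours also apply to the expected cost of \emph{Las Vegas} data structures,
which have free access to a random string but must always answer
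correctly.

\subsection{Previous Related Work}
Thorup~\cite{thorup} shows that a routine for sorting up to $n$ keys in
$S(n)$ time per key yields a priority queue, without melds, with $O(S(n))$
time per operation. Sorting takes only a linear number of probes, so such
queues have constant cell-probe complexity.

The work closest to ours is by Mendelson {\it et al.}~\cite{mttz}. They
start from any priority queue that supports insert, delete and find-min in
$pq(n)$ amortized time. From it they build a meldable queue in which
insert, meld and find-min take $O(1)$ amortized time and delete takes
$O(pq(N)+\alpha(N))$. This leaves open whether the additive $\alpha(N)$
comes from their method or from melding itself.

Kaplan {\it et al.}~\cite{kst} prove that meldable heaps need nonconstant
time if delete and decrease-key receive only an item, and not the heap
containing it. Their argument reduces from a Boolean form of union-find
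and depends on this feature of the interface. We know of no earlier
superconstant cell-probe lower bound for the three operations above.

For union-find itself, Tarjan's inverse-Ackermann upper
bound~\cite{tarjan} is matched by the cell-probe lower bound of Fredman
and Saks~\cite{fs}, whose proof uses finds that the data structure cannot
predict. Gabow and Tarjan~\cite{gt} achieve linear time when the tree of
possible \emph{unions} is known in advance. Meldable heaps correspond to
the opposite situation, in which the \emph{finds} are known in advance,
since the key of an item can reveal when that item will be needed.

\subsection{Our Results}
First, we show that $N$ operations on a meldable priority queue cost
\[
\Omega\Big(N+N\alpha(N)\,\frac{\log N}{w}\Big),
\]
even if all keys are at most $\log N$. Thus, for the usual word length
$w=\Theta(\log N)$, the additive term of Mendelson {\it et al.} is
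necessary.

Second, we give a deterministic cell-probe data structure that meets this
bound for every $w$. Hence, constant amortized cost is possible exactly
when $w=\Omega(\alpha(N)\log N)$.

Finally, we derive tight bounds for small keys on the word RAM and for
union-find with announced finds. Our cell-probe upper bound relies on free
computation and on items having $O(\log N)$ bits. We do not determine the
cost of melding for $w$-bit keys when $w$ is much larger than $\log N$.

The lower bound uses the information-transfer method of
P\u{a}tra\c{s}cu and Demaine~\cite{pd}. Transfer trees with nonuniform
degrees have also been used by Li {\it et al.}~\cite{llyz}, for succinct
dictionaries. In our tree, the degree of a node depends on the time at
which the node \emph{starts}. This gives the tree depth $\Omega(\alpha(N))$
and forces $\Omega(N\log N)$ bits to be transferred at each depth.

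\section{A Lower Bound for Melding} \label{sec_lower}

Let $n$ be a power of two. Our hard sequences have $n$ items, which we
identify with their names in $[n]$. Item $x$ has a key $\kappa(x)\in[R]$,
which is the round in which it will be extracted. The keys are fixed, and
only the melds are random. Algorithm~\ref{alg_hard} generates the sequence,
which has fewer than $3n$ operations.

\begin{algorithm}
\caption{A hard sequence of operations}
\label{alg_hard}
\begin{algorithmic}[1]
\STATE $H_{0,x}\leftarrow\texttt{make}(x)$, for each $x\in[n]$
\FOR{$j\leftarrow 1,\ldots,R$}
  \STATE $f_j\leftarrow$ a uniformly random two-to-one map from
         $[n/2^{j-1}]$ onto $[n/2^j]$
  \FOR{$y\leftarrow 1,\ldots,n/2^j$}
    \STATE $H_{j,y}\leftarrow\texttt{meld}(H_{j-1,z},H_{j-1,z'})$, where
           $f_j^{-1}(y)=\{z,z'\}$ and $z<z'$
  \ENDFOR
  \FOR{$y\leftarrow 1,\ldots,n/2^j$}
    \STATE call $\texttt{extractMin}(H_{j,y})$ once for each item of key
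           $j$ in $H_{j,y}$
  \ENDFOR
\ENDFOR
\end{algorithmic}
\end{algorithm}

We call iteration $j$ of the outer loop \emph{round $j$}. The maps $f_j$
are independent. Let $F_j=f_j\circ\cdots\circ f_1$, with $F_0$ the
identity. Then item $x$ is returned in round $j=\kappa(x)$, by the heap
$H_{j,F_j(x)}$.

The keys come from a \emph{schedule tree} with parameters
\[
\ell=\Big\lceil\log\frac{32w}{\log n}\Big\rceil
\qquad\text{and}\qquad
k=\Big\lfloor\frac{\alpha(n)-\ell-2}{2}\Big\rfloor .
\]
We assume until Theorem~\ref{thm_lower} that $k\ge1$. Note that
$\ell\ge6$, as $w\ge2\log n$. Each node $v$ of the tree spans an interval
$(a_v,b_v]$ of rounds, as follows.
\begin{itemize}
\item
The root has $a_v=0$ and one child. Any other node $v$ of depth less than
$k$ has $2^{a_v-a_{v'}}$ children, where $v'$ is its parent.
\item
The first child of $v$ starts at $a_v+\ell$. Each further child starts
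where the previous one ends, and $v$ ends where its last child ends.
\item
A node $v$ of depth $k$ is a leaf, and $b_v=a_v+1$.
\end{itemize}
Let $R$ be the end of the root's interval. We bound it in the Appendix.

\begin{lemma} \label{lem_rounds}
The number of rounds satisfies $n/2^R\ge 2\sqrt n$.
\end{lemma}

We give each node $v$ a set $X_v$ of items. The root gets $[n]$, and each
internal node divides its set equally among its children. The items of a
leaf $v$ get the key $b_v$. Thus, all keys in $X_v$ lie in $(a_v,b_v]$,
and the sets at each depth partition $[n]$. By induction on depth,
\[
|X_u|=n/2^{a_v}\qquad\text{for every child $u$ of $v$.}
\]
In other words, $u$ has as many items as there are heaps when its parent
starts. By the time $u$ itself starts, the number of heaps has dropped by
a factor of at least $2^\ell$.

We first show that the answers given during $u$ say a great deal about the
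first round of its parent. We write $\mathsf{H}$ for Shannon entropy.

\begin{lemma} \label{lem_entropy}
Let $u$ be a child of $v$. Let $Y=(F_R(x))_{x\in X_u}$, and let $Z$ be the
list of all the maps $f_j$ with $j\ne a_v+1$. Then
$\mathsf{H}(Y\mid Z)\ge\frac18|X_u|\log n$.
\end{lemma}
\begin{proof}
Put $a=a_v$ and $s=n/2^a=|X_u|$. Let $D=|F_a(X_u)|$, which is determined
by $Z$. By symmetry, each of the $s$ fibers of $F_a$ is a uniformly random
subset of $[n]$ of size $2^a$. Since $X_u$ has density $2^{-a}$, a given
fiber misses $X_u$ with probability at most $(1-2^{-a})^{2^a}\le 1/e$.
Hence, $\mathbb{E}[D]\ge s/2$.

Now fix $Z$, and let $P=n/2^R$. The distribution of the map
\[
\varphi=f_R\circ\cdots\circ f_{a+1}\colon[s]\to[P]
\]
is invariant under permutations of $[s]$, because that of $f_{a+1}$ is.
So $\varphi$ is uniform among the maps whose fibers all have size $s/P$.
The vector $Y$ determines $\varphi$ on the $D$ points of $F_a(X_u)$.
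Reveal $\varphi$ on $\lceil D/2\rceil$ of these points, one at a time.
Before each step, at least $s/2$ points of $[s]$ are unrevealed. Each
possible value therefore has conditional probability at most
\[
\frac{s/P}{s/2}=\frac2P\le\frac1{\sqrt n},
\]
by Lemma~\ref{lem_rounds}. For this value of $Z$, the entropy of $Y$ is
thus at least $\frac D2\cdot\frac12\log n$. Averaging over $Z$ proves the
lemma.
\qed
\end{proof}

Fix a deterministic data structure. For a child $u$ of $v$, let $T_u$ be
the set of probes made in rounds $(a_u,b_u]$ for which the previous probe
to the same cell was made in rounds $(a_v,a_u]$.

\begin{lemma} \label{lem_transfer}
For every nonroot node $u$, we have
$\mathbb{E}|T_u|\ge |X_u|\log n/(64w)$.
\end{lemma}
\begin{proof}
Let $v$, $s$, $Y$ and $Z$ be as above. Consider a message with three parts:
\begin{enumerate}
\item
For each probe in $T_u$, the address of its cell and the contents of that
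cell at the end of round $a_u$.
\item
The handles of the $n/2^{a_u}$ heaps at the end of round $a_u$, in order.
\item
For each round $j\in(a_u,b_u]$ and each $y\in[n/2^j]$, the number of
extractions from $H_{j,y}$.
\end{enumerate}
We use a flag bit before each entry of Part~1, and one more bit to end that
part. Parts~2 and~3 have fixed lengths, and each consists of at most
$n/2^{a_u}\le s/2^\ell$ words. The encoding is prefix-free, and by the
choice of $\ell$ its length is at most
\[
(2w+1)|T_u|+1+\frac{2ws}{2^\ell}\ \le\ (2w+1)|T_u|+1+\frac{s\log n}{16}.
\]

We claim that the message and $Z$ determine $Y$. A decoder first runs
Algorithm~\ref{alg_hard} through round $a_v$, which needs only maps in
$Z$. It skips the rounds $(a_v,a_u]$, which include the one round whose
map it lacks. It then simulates the rounds $(a_u,b_u]$. The operations of
these rounds, and their arguments, are determined by $Z$, Parts~2 and~3,
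and the handles returned during the simulation.

When an operation probes a cell, there are three cases. If the cell has
already been probed since the end of round $a_u$, the decoder knows its
contents from the simulation. Otherwise, if the cell is listed in Part~1,
its contents are given there. In the remaining case, the cell has not been
probed since the end of round $a_v$, and the decoder knows its contents
from the initial run.

Thus, the simulation is exact. For each $x\in X_u$, the decoder sees which
heap returns $x$ in round $j=\kappa(x)$, and so it learns $F_j(x)$. It then
applies $f_{j+1},\ldots,f_R$, which are in $Z$, to obtain $F_R(x)$. This
proves the claim.

The expected length of the message is therefore at least
$\mathsf{H}(Y\mid Z)$. By Lemma~\ref{lem_entropy},
\[
(2w+1)\,\mathbb{E}|T_u|\ \ge\ \frac{s\log n}{16}-1\ \ge\ \frac{3s\log n}{64},
\]
where we use $\log n\ge64$, which holds because $k\ge1$ forces
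$\alpha(n)\ge10$. Since $2w+1\le3w$, the lemma follows.
\qed
\end{proof}

It remains to add up these bounds.

\begin{theorem} \label{thm_lower}
For every Las Vegas meldable priority queue, there is a sequence of at
most $N$ operations, with all keys at most $\log N$, whose expected cost
is $\Omega(N+N\alpha(N)\log N/w)$.
\end{theorem}
\begin{proof}
Let $n$ be the largest power of two with $3n\le N$. Then $n>N/6$, so
$\alpha(n)=\alpha(N)-O(1)$. Every operation costs at least one, so there is
nothing to prove if $w\ge\alpha(n)\log n$ or if $\alpha(n)$ is bounded by
a constant. Otherwise, $\ell\le\log\alpha(n)+6$, and hence
$k=\Omega(\alpha(N))$. By Lemma~\ref{lem_rounds}, all keys are at most
$R\le\log N$.

Fix the random string of the data structure. We claim that the sets $T_u$
are pairwise disjoint. Suppose that a probe lies in both $T_u$ and
$T_{u'}$, where $u\ne u'$. Its round is spanned by both nodes, so one of
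them, say $u$, is a proper ancestor of the other. Let $v'$ be the parent
of $u'$, so that $a_{v'}\ge a_u$. The previous probe to the same cell was
then made no later than round $a_u$, and also after round $a_{v'}$, which
is impossible.

By Lemma~\ref{lem_transfer}, the expected number of probes is at least
\[
\sum_{i=1}^{k}\ \sum_{u\text{ at depth }i}\frac{|X_u|\log n}{64w}
\ =\ \frac{kn\log n}{64w}.
\]
This holds for every random string. Hence, for some fixed choice of the
maps $f_j$, it holds in expectation over the random string.
\qed
\end{proof}

\section{A Matching Data Structure} \label{sec_upper}

In this section, we show that the bound of Theorem~\ref{thm_lower} is
tight, including its dependence on $w$. We organize each heap like a
binomial queue~\cite{vuillemin}, and we move items through buffers that are
refilled on demand, as in lazy funnelsort~\cite{bf}. Items skip most levels
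along a sparse system of shortcuts, in the spirit of those used for range
queries~\cite{as,yao82}.

Order the items by key, breaking ties by name. Let
$B=\lfloor w/(2\lceil\log N\rceil)\rfloor\ge1$, so that a cell holds $B$
items, and let $h=\alpha(N)+1$.

The shortcuts are given by the \emph{rank tree}. This is the ordered tree
of height $h$, with nodes numbered $0,1,2,\ldots$ in preorder, in which
each node $i$ of depth less than $h$ has $i+1$ children. Let $p(j)$ and
$d(j)$ be the parent and the depth of node $j$. We verify its properties in
the Appendix.

\begin{lemma} \label{lem_ranktree}
The rank tree has the following properties.
\begin{itemize}
\item[(i)] It has at least $N$ nodes.
\item[(ii)] If $p(j)<i<j$, then all children of $i$ lie strictly between
$i$ and $j$.
\item[(iii)] $\sum_{j\ge1}d(j)\,2^{-p(j)}\le12$.
\end{itemize}
\end{lemma}

Each \texttt{make} creates a \emph{block} of rank $0$. A block of rank $j$
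is created by \emph{linking} two blocks of rank $j-1$, to which it keeps
pointers. The blocks reachable by these pointers are its
\emph{sub-blocks}. Each block is linked at most once, so at most $N/2^j$
blocks of rank $j$ are ever created. In particular, every rank is a node
of the rank tree.

Every block has a \emph{buffer}, which is an array of items, packed $B$ to
a cell, that is consumed from the front. The \emph{content} of a block is
the set of items in its own buffer and in those of its sub-blocks. A block
may be marked \emph{exhausted}. We maintain two invariants:
\begin{itemize}
\item[(a)]
The buffer of a block is sorted, and its items are smaller than all other
items in the content of the block.
\item[(b)]
The content of an exhausted block lies entirely in its buffer.
\end{itemize}
A block of rank $0$ starts out exhausted, with its item in its buffer.
Other blocks start out unmarked, with empty buffers.

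\begin{definition}[inputs]
Let $X$ be a block of rank $j\ge1$. Its \emph{primary inputs} are its
sub-blocks of rank $p(j)$. Its \emph{secondary inputs} are its sub-blocks
of ranks strictly between $p(j)$ and $j$. We write $q(X)=2^{j-p(j)}$ and
$d(X)=d(j)$.
\end{definition}

Thus, $X$ has fewer than $2q(X)$ inputs. By
Lemma~\ref{lem_ranktree}(iii), summing over all blocks of positive rank
gives
\begin{equation} \label{eq_sum}
\sum_X q(X)\ \le\ \sum_X d(X)\,q(X)\ \le\
\sum_{j\ge1}\frac N{2^j}\,d(j)\,2^{j-p(j)}\ \le\ 12N.
\end{equation}
Algorithm~\ref{alg_refill} refills a block that has an empty buffer and is
not exhausted. Apart from its own recursive calls, we apply it only to
blocks that have not yet been linked into larger ones.

\begin{algorithm}
\caption{\texttt{refill}$(X)$}
\label{alg_refill}
\begin{algorithmic}[1]
\WHILE{the buffer of $X$ has fewer than $B\cdot q(X)$ items}
  \FORALL{primary inputs $Y$ that have empty buffers and are not exhausted}
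    \STATE \texttt{refill}$(Y)$
  \ENDFOR
  \IF{the buffers of all inputs are empty}
    \STATE mark $X$ exhausted and return
  \ENDIF
  \STATE move the smallest front item of an input buffer to the end of
         the buffer of $X$
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{lemma} \label{lem_refill}
Algorithm~\ref{alg_refill} preserves the invariants, and each call
\texttt{refill}$(X)$ accounts for $O(q(X))$ probes.
\end{lemma}
\begin{proof}
We use induction on rank. Consider the smallest item $x$ in the content of
$X$ that is not yet in its buffer. If $x$ is in the buffer of a secondary
input, then it is at the front. Otherwise, $x$ is the smallest item in the
content of a primary input. After lines 2--4, it is at the front of that
input's buffer, by (a) and (b). So line~8 moves $x$, and line~6 is reached
only if there is no such item. This gives the invariants for $X$. The move
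cannot violate them for a sub-block of $X$, whose content only shrinks, or
for a block above $X$, whose buffer and content do not change.

The call finds its inputs with $O(q(X))$ probes. It keeps their records,
and the current cell of each of their buffers, in private memory. It reads
another cell when the front of a buffer crosses a cell boundary. Since it
moves at most $Bq(X)$ items from fewer than $2q(X)$ inputs, this happens
$O(q(X))$ times, plus $O(1)$ times for each recursive call. We charge the
latter to the recursive call. Writing the new buffer and the updated
records takes another $O(q(X))$ probes.
\qed
\end{proof}

\begin{lemma} \label{lem_moves}
Over a sequence of $N$ operations, line~8 is executed at most $Nh+12BN$
times.
\end{lemma}
\begin{proof}
We first show that no secondary input of a block $X$ is refilled after $X$
is created. Otherwise, take such an input $Y$ of maximum rank $i$, and let
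$j$ be the rank of $X$. As $Y$ has been linked, it is refilled by a
recursive call from a block $X'$ above it, whose rank is a child of $i$. By
Lemma~\ref{lem_ranktree}(ii), that rank lies strictly between $i$ and $j$.
So $X'$ is also a secondary input of $X$, which contradicts the choice of
$Y$. It follows that at most $Bq(Y)$ items are ever taken from a block $Y$
in its role as a secondary input.

Define the depth of an item to be $d(j)$ while it is in the buffer of a
block of rank $j$. The depth starts at $0$ and never exceeds $h$. A move
from a primary input raises it by exactly one. A move from a secondary
input $Y$ lowers it by at most $d(Y)-1$. Hence, the number of moves of an
item is at most $h$ plus the sum of $d(Y)$ over its moves from secondary
inputs $Y$. By (\ref{eq_sum}), the total is at most
\[
Nh+\sum_Y B\,q(Y)\,d(Y)\ \le\ Nh+12BN.
\]
\qed
\end{proof}

\begin{theorem} \label{thm_upper}
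There is a deterministic meldable priority queue that executes any $N$
operations at cell-probe cost $O(N+N\alpha(N)\log N/w)$. It also reports
the minimum of a heap with $O(1)$ probes.
\end{theorem}
\begin{proof}
A heap is a collection of unlinked blocks of distinct ranks, stored in a
table indexed by rank. Whenever one of these blocks has an empty buffer
and is not exhausted, we refill it. The front items of the nonempty buffers
are kept in an \emph{index}, with pointers to their blocks. By the
invariants, the minimum of the index is the minimum of the heap.

For the index, we use the deterministic structure of P\u{a}tra\c{s}cu and
Thorup~\cite{pt}. It maintains $s$ one-word integers under insertion,
deletion, rank and select in $O(1+\log s/\log w)$ time per operation. This
is constant here, as $s\le\log N+1$.

To perform \texttt{extractMin}, we remove the minimum from the index and
from its buffer, refill if needed, and update the index. To perform
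\texttt{meld}, we use the \emph{weight} of a heap, which is the number of
\texttt{make} operations that contributed to it. We add the blocks of the
lighter heap to the heavier one, linking blocks of equal rank as in binary
addition, and we update the index for each block added or removed.

There are fewer than $N$ links in all. A heap of weight $W$ has at most
$1+\lfloor\log W\rfloor$ blocks in its table. For each $t\ge0$, at most
$N/2^t$ melds join two heaps of weight at least $2^t$. So all melds
together add at most $\sum_t N/2^t\le2N$ blocks. Thus, the cost outside of
refills is $O(N)$.

Every refill of $X$, except possibly the last, moves exactly $Bq(X)$
items. By Lemma~\ref{lem_refill}, the refills of $X$ therefore cost
$O(q(X))$, plus $O(1/B)$ for each item moved. By (\ref{eq_sum}) and
Lemma~\ref{lem_moves}, all refills together cost
\[
O\Big(12N+\frac{Nh+12BN}{B}\Big)
=O\Big(N+N\alpha(N)\,\frac{\log N}{w}\Big).
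\]
The tables, indexes and buffers occupy $O(N\log N)$ cells, so $w$-bit
addresses suffice.
\qed
\end{proof}

\section{Small Keys and Announced Finds} \label{sec_apps}

The keys in Theorem~\ref{thm_lower} are so small that sorting them is
trivial. As a result, the separation between meldable and ordinary queues
does not depend on free computation.

\begin{theorem}
Consider a word RAM with $w=\Theta(\log N)$, and keys that are at most
$\log N$. Priority queues without melds take $O(1)$ worst-case time per
operation, whereas the amortized complexity of meldable priority queues is
$\Theta(\alpha(N))$.
\end{theorem}
\begin{proof}
Without melds, keep a doubly linked list for each key, and one word whose
bits record which lists are nonempty. Only this word has to be initialized,
and its lowest set bit can be found in constant time~\cite{fw}. Applying
the transformation of Mendelson {\it et al.}~\cite{mttz} to this queue
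gives a meldable queue with $O(\alpha(N))$ amortized time.
Theorem~\ref{thm_lower} gives the matching lower bound.
\qed
\end{proof}

In \emph{union-find with announced finds}, we start with at most $N$
singleton sets and a list $x_1,x_2,\ldots$ of at most $N$ elements. The list
may be preprocessed for free. Unions and finds then arrive online. A union
receives the handles of two sets and returns the handle of their union.
Distinct sets have distinct handles, which change only in unions. The $t$th
find returns the handle of the set that currently contains $x_t$.

\begin{theorem}
The total cell-probe cost of union-find with announced finds is
$\Theta(N+N\alpha(N)\log N/w)$, for both deterministic and Las Vegas data
structures.
\end{theorem}
\begin{proof}
For the lower bound, announce the elements of $[n]$ in order of $\kappa$.
In Algorithm~\ref{alg_hard}, replace the melds by unions, and replace the
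extractions of round $j$ by the finds of the elements of key $j$. The
decoder of Lemma~\ref{lem_transfer} can repeat the preprocessing, since the
list is fixed. In each round $j$ that it simulates, it knows the handle of
every set $H_{j,y}$, so the answer to the find of $x$ gives it $F_j(x)$.
The rest of Section~\ref{sec_lower} is unchanged.

For the upper bound, give each set a heap with an item of key $t$ for each
pending find $t$ such that $x_t$ is in the set. A set with no such finds
needs no heap. A union melds the two heaps. We also keep an array
$\mathit{owner}$. Initially, and after every operation on a set whose heap
is nonempty, we write the handle of the set to $\mathit{owner}[t]$, where
$t$ is the minimum key of its heap.

When the $t$th find arrives, $t$ is the smallest key in any heap. Hence,
$\mathit{owner}[t]$ is the handle of the set containing $x_t$. We return
this handle and extract the minimum of that set's heap. This takes $O(N)$
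heap operations in all, and the bound follows from
Theorem~\ref{thm_upper}.
\qed
\end{proof}

\appendix

\section{Appendix}

\subsection{Proof of Lemma \ref{lem_rounds}}

For $x\ge1$, the value $A_i(x)$ is increasing in both $i$ and $x$. We also
have $A_2(x)=2^{x+1}(x+1)-1$, and
\begin{equation} \label{eq_ack}
A_i(x+1)\ \le\ A_i(A_i(x))\ \le\ A_{i+1}(x).
\end{equation}

We claim that every nonroot node $v$ of height $g$ in the schedule tree
satisfies $b_v\le A_{2g+2}(a_v)$. This is clear for leaves. Let $g\ge1$,
and put $a=a_v\ge\ell$. The node has at most $2^a$ children, the first of
which starts at $a+\ell\le2a$. The number $y=A_{2g+1}(a)$ is at least
$A_2(a)$, and hence at least both $2^a$ and $2a$. By induction and
(\ref{eq_ack}),
\[
b_v\ \le\ A_{2g}^{(2^a)}(2a)\ \le\ A_{2g}^{(y+1)}(y)
\ =\ A_{2g+1}\big(A_{2g+1}(a)\big)\ \le\ A_{2g+2}(a),
\]
which proves the claim.

The only child of the root has height $k-1$ and starts at $\ell$. Put
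$j=2k+\ell$. The claim and repeated use of (\ref{eq_ack}) give
$R\le A_{2k}(\ell)\le A_j(1)$. By the choice of $k$, we have
$j+1<\alpha(n)$. Therefore,
\[
n\ >\ A_{j+1}(1)\ =\ A_j(A_j(1))\ \ge\ A_3(R)\ \ge\ A_2(A_2(R))\ \ge\
2^{2R+2},
\]
where the last step uses $A_2(x)\ge2^x$ and $A_2(R)\ge2R+2$. Thus,
$2^R\le\sqrt n/2$, as required.
\qed

\subsection{Proof of Lemma \ref{lem_ranktree}}

For (i), consider a node numbered $i$ of height $g$, and let $G_g(i)$ be
one more than the largest number in its subtree. Then $G_0(i)=i+1$. An
internal node $i$ has $i+1$ children, the first of which is numbered $i+1$,
so
\[
G_{g+1}(i)=G_g^{(i+1)}(i+1).
\]
By induction on $g$, we get $G_g(i)\ge A_g(i)$. Node $1$ has height
$h-1=\alpha(N)$, so the tree has at least $A_{\alpha(N)}(1)\ge N$ nodes.

For (ii), the nodes strictly between $p(j)$ and $j$ in preorder are exactly
those in the subtrees of the earlier siblings of $j$. The children of such
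a node $i$ lie in the same subtree and come after $i$.

For (iii), note that $d(i)\le i$ for every node $i$. So node $i$ has at
most $i+1$ children, each of depth at most $i+1$. Hence,
\[
\sum_{j\ge1}d(j)\,2^{-p(j)}\ \le\ \sum_{i\ge0}\frac{(i+1)^2}{2^i}\ =\ 12.
\]
\qed

\end{document}
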